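\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[arrow,matrix]{xy}
\let\mod=\undefined
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Grass}{Grass}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\mod}{mod}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\BM}{{\mathbb M}}
\newcommand{\BP}{{\mathbb P}}
\newcommand{\CE}{{\mathcal E}}
\newcommand{\CF}{{\mathcal F}}
\newcommand{\CH}{{\mathcal H}}
\newcommand{\CK}{{\mathcal K}}
\newcommand{\CO}{{\mathcal O}}
\newcommand{\CU}{{\mathcal U}}
\newcommand{\SO}{{\mathscr O}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\ov}{\overline}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
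\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
\numberwithin{equation}{section}
\begin{document}
\title{Singularities of orbit closures in module varieties\\
with locally finitely many orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an orbit closure for simultaneous conjugation of tuples of
square matrices over an algebraically closed field of any
characteristic. Zwara proved that $X$ is regular along each orbit of
codimension one. We extend this to arbitrary codimension: $X$ is
normal, Cohen--Macaulay and pseudo-rational at every point which has a
neighbourhood meeting only finitely many orbits. In characteristic zero
we also show, with no finiteness assumption, that the $(c-1)$-st direct
image of the structure sheaf of a resolution vanishes along every orbit
of codimension $c\geq 2$. The proofs use Koszul complexes and
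Grothendieck duality on the square of a transversal slice.
\end{abstract}

\section{Introduction and the main results}

We work over an algebraically closed field $k$ of arbitrary
characteristic. Let $A$ be an associative $k$-algebra with identity,
generated by $t$ elements. An $A$-module structure on $k^d$ is
determined by the matrices of the generators, so these structures form
a closed subvariety $\mod_A^d(k)$ of $[\BM_d(k)]^t$. The group
$G=\GL_d(k)$ acts by simultaneous conjugation, written $g\star M$, and
the orbit $\CO_M$ consists of the modules isomorphic to $M$. We study
the closure $\ov{\CO}_M$ at a point $N$, and put
$$
c=\dim\CO_M-\dim\CO_N.
$$

Answering a question of Bongartz \cite{Bmin}, Zwara proved in
\cite[Theorem 1.1]{Zone} that $\ov{\CO}_M$ is regular at $N$ if $c=1$.
For an orbit of codimension one regularity is equivalent to normality,
and $\CO_M\cup\CO_N$ is open in $\ov{\CO}_M$. Our main result shows that
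finiteness of the number of orbits near $N$ is enough for normality,
whatever the codimension.

Recall from \cite{LT} that a variety $Z$ is \emph{pseudo-rational} if it
is normal and Cohen--Macaulay, and $\rho_*\omega_Y=\omega_Z$ for every
proper birational morphism $\rho:Y\to Z$ with $Y$ normal. In
characteristic zero this means that $Z$ has rational singularities
\cite[\S5.1]{KM}.

\begin{thm} \label{main1}
Let $M$ be a point of $\mod_A^d(k)$ and let $\CU$ be an open subset of
$\ov{\CO}_M$ which meets only finitely many orbits. Then $\CU$ is
pseudo-rational. In particular, it is normal and Cohen--Macaulay.
\end{thm}

No condition is imposed on $A$, and $\ov{\CO}_M$ may contain infinitely
many orbits outside $\CU$. We single out two cases. The first one
contains Zwara's theorem.

\begin{cor}
The variety $\ov{\CO}_M$ is normal and Cohen--Macaulay at $N$ if
$\ov{\CO}_N$ is an irreducible component of $\ov{\CO}_M\setminus\CO_M$.
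It is normal and Cohen--Macaulay everywhere if $M$ has only finitely
many degenerations up to isomorphism.
\end{cor}

Earlier results for $c>1$ restrict the algebra or the form of the
modules. Normality and the Cohen--Macaulay property were proved for
Dynkin quivers of types $\mathbb A$ and $\mathbb D$ in \cite{BZ} and for
Brauer tree algebras in \cite{SZ}. Over representation finite algebras
orbit closures are unibranch \cite{Zuni}. Minimal singularities for
Dynkin quivers and for matrix pencils are described in \cite{Bmin} and
\cite{BB}, and several cases with $c=2$ are treated in \cite{Ztwo},
\cite{Zrat} and \cite{Zext}. The finiteness assumption in
Theorem~\ref{main1} cannot be dropped: an orbit closure for the
Kronecker quiver may be neither normal nor Cohen--Macaulay \cite{Zbad}.

A part of the conclusion survives in the presence of families of orbits.
For a $G$-invariant open neighbourhood $\CU$ of $N$ in $\ov{\CO}_M$, let
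$\CU_j$ be the union of its orbits of dimension $j$. The \emph{number of
parameters} at $N$ is
$$
\mu=\min_{\CU}\,\max_j\,(\dim\CU_j-j).
$$
Thus $\mu=0$ if and only if some neighbourhood of $N$ meets finitely
many orbits, and $\mu\leq c-1$ whenever $c\geq1$.

\begin{thm} \label{main2}
Assume that $k$ has characteristic zero. Let $N$ be a point of
$\ov{\CO}_M$ with $c\geq 2$ and let $\pi:Z\to\ov{\CO}_M$ be a resolution
of singularities.
\begin{enumerate}
\item[(1)] The sheaf $R^{c-1}\pi_*\SO_Z$ vanishes at $N$.
\item[(2)] If some neighbourhood of $N$ has rational singularities
outside $\CO_N$, then $R^i\pi_*\SO_Z$ vanishes at $N$ for all
$i\geq\max(\mu,1)$.
\end{enumerate}
\end{thm}

In Section~\ref{proofs} we deduce both theorems from two propositions on
the local cohomology of a transversal slice. Section~\ref{koszul}
contains the necessary facts on Koszul complexes. The propositions are
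proved in Sections~\ref{proofA} and~\ref{proofB}, and
Section~\ref{remarks} gives applications to other group actions.

Some of the ideas have earlier sources. Modifying an orbit closure by
means of limits of homomorphism spaces is due to Zwara \cite{Zuni}, and
his determinant argument with bimodules in \cite[\S4]{Zone} is a
one-dimensional precursor of our use of the diagonal. Controlling
cohomology by moving the diagonal goes back to Bloch and Srinivas
\cite{BS}; for coherent cohomology see \cite{CR}. The Koszul complex of
a vector field is the complex of Carrell and Lieberman \cite{CL}. Our
reference for duality theory is \cite{Har}.

\section{The proofs of Theorems~\ref{main1} and~\ref{main2}}
\label{proofs}

From now on varieties are reduced and of pure dimension, but possibly
reducible. A \emph{modification} is a proper birational morphism. We
write $\omega_Z^\bullet$ for the normalized dualizing complex of a
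variety $Z$ and $\omega_Z$ for its lowest cohomology sheaf, in degree
$-\dim Z$. This is a torsion free sheaf of rational forms of top degree.
It contains the forms which are regular at all prime divisors of the
normalization, and consists of them if $Z$ is normal.

A normal Cohen--Macaulay variety $Z$ is therefore pseudo-rational if and
only if each local section of $\omega_Z$ is regular at every divisorial
valuation centred in its domain. In particular, the property is local.
We shall use the following standard consequence of Abhyankar's
inequality: the restriction of a divisorial valuation to a subfield
containing $k$ is trivial or, up to a multiple, divisorial.

\begin{lem} \label{smooth}
Let $f:Z'\to Z$ be smooth and surjective. Then $Z'$ is pseudo-rational
if and only if $Z$ is.
\end{lem}

\begin{proof}
Normality and the Cohen--Macaulay property pass in both directions. The
condition on modifications descends by flat base change. It ascends by
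the fact on valuations just recalled, since $\omega_{Z'}$ is locally
generated by the forms $f^*\eta\wedge\alpha$ with $\eta$ in $\omega_Z$
and $\alpha$ a K\"ahler form.
\end{proof}

Fix $N\in\ov{\CO}_M$ with $c\geq1$. Put $E=\BM_d(k)$, $V=E^t$,
$[x,y]=\dim_k\Hom_A(x,y)$ and $h=[M,M]$, so that $[N,N]=h+c$. For
$x,y\in V$ consider the linear map
$$
\delta_{x,y}:E\to V,\qquad f\mapsto(fx_i-y_if)_{1\leq i\leq t}.
$$
It satisfies $\delta_{x,y}(1)=x-y$. If $x$ and $y$ are $A$-modules, its
kernel is $\Hom_A(x,y)$, and $\im\delta_{y,y}$ is the tangent space to
$\CO_y$ at $y$. Choose decompositions
$$
E=E_0\oplus E_1,\quad V=V_0\oplus V_1,\qquad\text{where }
E_0=\End_A(N),\quad V_1=\im\delta_{N,N}.
$$
For a linear map $\delta:E\to V$ let $\Delta$ be the determinant, in
fixed bases, of its block $E_1\to V_1$. If $\Delta\neq0$, there is a
unique linear map $\sigma:E_0\to E$ such that
$$
\sigma(a)-a\in E_1\quad\text{and}\quad\delta\sigma(a)\in V_0
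\qquad\text{for all }a\in E_0.
$$
It maps $\ker(\delta\sigma)$ isomorphically onto $\ker\delta$. For
$\delta=\delta_{x,y}$ we write $\Delta_{x,y}$ and $\sigma_{x,y}$.

Let $\CU$ attain the minimum in the definition of $\mu$. Choose an
affine open neighbourhood $S$ of $N$ in $N+V_0$ on which
$\Delta_{y,y}\neq0$. The action $G\times S\to V$ is then smooth. Hence
the scheme $X=S\cap\ov{\CO}_M$ is a variety of dimension $c$, the map
$G\times X\to\ov{\CO}_M$ is smooth, and $X\cap\CO_M$ is smooth and dense
in $X$. Shrinking $S$, we assume that $X\subseteq\CU$ and
$X\cap\CO_N=\{N\}$.

Put $\Sigma=k[S]$ and $R=k[X]$. For a complex $C$ of $\Sigma$-modules
with finitely generated total cohomology, put
$C^\vee=\mathbf R\!\Hom_\Sigma(C,\omega_S^\bullet)$. By local duality,
the local cohomology $H^i_N(C)$ is Matlis dual to $H^{-i}(C^\vee)_N$.
If $Y\to X$ is proper, then the dual of $R\to\RG(Y,\SO_Y)$ is the trace
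$\RG(Y,\omega_Y^\bullet)\to\omega_X^\bullet$.

\begin{prop} \label{propA}
Let $Y\to X$ be a modification and let $X'\to X$ be a birational
morphism, not necessarily proper, with $X'$ pseudo-rational. Put
$$
C=\RG(Y,\SO_Y),\qquad C'=\RG(X',\SO_{X'}),\qquad
R'=\begin{cases}R&\text{if }\mu=0,\\
\tau_{<\mu}C'&\text{if }\mu>0,\end{cases}
$$
and let $Q$ and $Q'$ be the cones of $R\to C$ and $R'\to C'$. Then there
is a diagram in the derived category of $\Sigma$-modules
$$
\xymatrix{
R\ar[r]\ar[d]^{u_0}&C\ar[r]\ar[d]^{u_1}&Q\ar[r]\ar[d]^{u_2}
 &R[1]\ar[d]^{u_0[1]}\\
R'\ar[r]&C'\ar[r]&Q'\ar[r]&R'[1],}
$$
commutative up to a sign in the last square, such that:
\begin{enumerate}
\item[(1)] $u_0$ and $u_1$ are the identity over a dense open subset of
$X$;
\item[(2)] the composition $H^i_N(Q)\to H^i(Q)\xrightarrow{u_2}H^i(Q')$
is zero for all $i$.
\end{enumerate}
\end{prop}

The second proposition replaces the Grauert--Riemenschneider vanishing
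theorem, which is not available in positive characteristic.

\begin{prop} \label{propB}
Assume that $\mu=0$ and that $X$ is normal and irreducible. Then there
is a modification $Y\to X$ such that
$H^i_N(R)\to H^i_N(\RG(Y,\SO_Y))$ is zero for all $i<c$.
\end{prop}

\begin{proof}[Deduction of Theorem~\ref{main1}]
We may replace $\CU$ by $G\star\CU$, and we use induction on the number
of its orbits. A single orbit is smooth. Otherwise choose $N$ whose
orbit is closed in $\CU$, and construct $X$ as above. Then $\mu=0$. By
induction and Lemma~\ref{smooth}, the variety $X'=X\setminus\{N\}$ is
pseudo-rational, and it suffices to prove the same for a neighbourhood
of $N$ in $X$.

We apply Proposition~\ref{propA} to $X'$ and any modification $Y$. Here
$Q'\simeq\RG_N(R)[1]$, so $H^i_N(Q')=H^i(Q')$. Thus $H^i_N(u_2)=0$ by
(2), while $u_0=1$ by (1). The last square shows that the connecting
maps $H^i_N(Q)\to H^{i+1}_N(R)$ vanish. Equivalently,
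\begin{equation} \label{inj}
H^i_N(R)\to H^i_N(\RG(Y,\SO_Y))\quad\text{is injective for all }i.
\end{equation}

First let $Y$ be the normalization. Then $Q$ is a module of finite
length and $H^0_N(C)=0$, so the connecting map embeds $Q$ in $H^1_N(R)$.
Hence $Q=0$ and $X$ is normal. After shrinking $S$ we may assume that
$X$ is irreducible. Now \eqref{inj} and Proposition~\ref{propB} give
$H^i_N(R)=0$ for $i<c$, so $X$ is Cohen--Macaulay. Finally, let
$\rho:Y\to X$ be any normal modification. The dual of \eqref{inj} for
$i=c$ says that $\rho_*\omega_Y\to\omega_X$ is surjective at $N$.
\end{proof}

\begin{proof}[Deduction of Theorem~\ref{main2}]
The sheaves in question do not depend on the resolution and commute with
smooth base change. We may therefore replace $\pi$ by a resolution
$Y\to X$. We apply Proposition~\ref{propA} with $X'=Y$. By the
Grauert--Riemenschneider theorem, $C^\vee$ is a shift of the torsion
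free $R$-module $\Gamma(Y,\omega_Y)$. Hence an endomorphism of $C$ is
determined over a dense open set, and $u_1=1$. Since
$\Hom(R[1],Q')=0$, the middle square forces $u_2$ to be the natural map
$Q\to Q'$.

Let $i\geq\max(\mu,1)$. Then $H^i(Y,\SO_Y)=H^i(Q)=H^i(Q')$, so
$H^i_N(Q)\to H^i(Q)$ is zero. Consequently $H^i(Y,\SO_Y)_N$ embeds in
$H^i(X^*,Q)$, where $X^*$ is the punctured spectrum of $\SO_{X,N}$. In
case (2) the complex $Q$ vanishes on $X^*$, and we are done. In general,
the support of $H^j(Q)$ has dimension at most $c-1-j$. This is clear for
$j=0$, and for $j>0$ the fibres of $Y\to X$ over this support have
dimension at least $j$. The support thus meets $X^*$ in dimension at
most $c-2-j$. Therefore $H^{c-1}(X^*,Q)=0$, which proves (1) because
$c-1\geq\max(\mu,1)$.
\end{proof}

\section{Koszul complexes}
\label{koszul}

For a section $w$ of a vector bundle $\mathcal W$, let $K(w)$ be the
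complex with $\bigwedge^j\mathcal W^*$ in degree $-j$, whose
differential is contraction with $w$. A homomorphism
$g:\mathcal W\to\mathcal W'$ induces a chain map $g^*:K(gw)\to K(w)$.
For an automorphism $g$ of $\mathcal W$ put
$$
\adj(g)=\det(g)\cdot(g^{-1})^*:K(w)\to K(gw).
$$
Up to sign, the entries of $\adj(g)$ are minors of $g$. So this chain
map is defined for every endomorphism $g$, and it is the identity on the
top exterior power. We often omit pull-backs from the notation.

We first explain how Koszul complexes produce morphisms. Until the end
of Lemma~\ref{kernel}, $S$ may be any affine open subset of an affine
space, say of dimension $m$, and $\Sigma=k[S]$. Let $K=K(x-y)$ on
$S\times S$. For bounded complexes $C'$ and $F$ of $\Sigma$-modules put
$$
\langle C',F\rangle=\Hom_{\Sigma\otimes_k\Sigma}(K,C'\otimes_kF).
$$
This is exact in each variable. Since $K$ is a self-dual free resolution
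of the diagonal,
$$
\langle C',F\rangle\simeq
C'\otimes^{\mathbf L}_\Sigma F\otimes_\Sigma(\Omega^m_S)^{-1}[-m].
$$
If $F\simeq C^\vee$, the right hand side is
$\mathbf R\!\Hom_\Sigma(C,C')$, as $\Sigma$ is regular. Hence a chain
map $\theta:K\to C'\otimes_kF$, which we call an \emph{integral kernel},
determines a morphism $u_\theta:C\to C'$ in the derived category,
naturally in $C$ and $C'$.

\begin{lem} \label{kernel}
\begin{enumerate}
\item[(1)] If $\theta(K^0)=0$, then the composition
$H^i_N(C)\to H^i(C)\xrightarrow{u_\theta}H^i(C')$ vanishes for all $i$
and all points $N$ of $S$.
\item[(2)] Let $U\subseteq S$ be smooth and closed of dimension $c$,
let $C=C'=k[U]$ and $F=\Omega^c_U[c]$, and let $f\in k[U\times U]$.
Assume that near each point of the diagonal of $U\times U$ there are
generators $s=(s_1,\ldots,s_c)$ of its ideal and a matrix $\beta$ with
$x-y=\beta s$, such that $\theta$ is homotopic to $f$ times
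$$
K(\beta s)\xrightarrow{\ \beta^*\ }K(s)
\xrightarrow{\ d_ys_1\wedge\cdots\wedge d_ys_c\ }
\SO_U\boxtimes\Omega^c_U[c].
$$
Then $u_\theta$ is multiplication by $\pm f(x,x)$, with a sign depending
only on $m$ and $c$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We use only that $\theta(1)$ vanishes in $H^0(C'\otimes_kF)$, a
condition preserved by morphisms into $C$. Each element of $H^i_N(C)$
comes from a morphism $J[-i]\to C$ with $J$ a module of finite length.
After a shift we may thus assume that $C=J$ and $F=J^*=\Hom_k(J,k)$.
Then
$$
\langle C',J^*\rangle=\Hom_\Sigma(K\otimes_\Sigma J,C'),
$$
where the tensor product is taken over the second copy of $\Sigma$. The
complex $K\otimes_\Sigma J$ is a free resolution of $J$ beginning with
$\Sigma\otimes_kJ$. This gives a second identification of
$H^0\langle C',J^*\rangle$ with $\Hom(J,C')$, under which $\theta$ acts
on cohomology by $\theta(1)\in H^0(C')\otimes_kJ^*$, that is, by zero.
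Both identifications are natural in $C'$, so by Yoneda's lemma they
differ by an automorphism of $J$.

(2) The displayed map is the augmentation of $K$ followed by the
fundamental class of the diagonal, and is independent of $s$ and
$\beta$. Take local coordinates $z_1,\ldots,z_m$ on $S$ such that $U$ is
defined by $z_{c+1},\ldots,z_m$, and let $s_i=z_i(x)-z_i(y)$. The
computation is then a tensor product of the cases $m=c=1$ and $m=1$,
$c=0$. In both of them the displayed map gives $\pm1$.
\end{proof}

We return to the spaces $E$ and $V$. Put $\Gr=\Grass(E,h)$ and
$\ee=\End_k(E)$. Each $b\in\ee$ defines a vector field on $\Gr$. Let
$$
\CK=(\Omega^\bullet_{\Gr},\iota_b)
$$
be the corresponding Koszul complex on $\Gr\times\ee$. Consider the
vector space $P=\{\delta\in\Hom_k(E,V);\;\delta(1)\in V_0\}$ and the
schemes
$$
\tilde P=\{(H,\delta)\in\Gr\times P;\;\delta H=0\},\qquad
Z=\{(H,\delta,b)\in\tilde P\times\ee;\;bH\subseteq H\}.
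$$
Since $\ee$ maps onto each tangent space of $\Gr$, the complex $\CK$ on
$\Gr\times\ee$ is a resolution of the structure sheaf of the subbundle
$\{bH\subseteq H\}$. Likewise, on $\tilde P\times\ee$ it is a resolution
of $\SO_Z$.

If $(H,\delta)\in\tilde P$ and $\Delta\neq0$, then $H\cap E_1=0$. So the
locus $\Delta\neq0$ in $\tilde P$ is covered by affine open sets, which
we call \emph{charts}, each lying over an open subset of $\Gr$ equipped
with a surjection $q:E\otimes\SO\to\SO^c$ with kernel $H\oplus E_1$. Put
$q_0=q|_{E_0}$ and $s=q(1)$. On a chart $\sigma$ maps $\ker q_0$ onto
$H$. Hence there is a unique $\beta:\SO^c\to V_0\otimes\SO$ with
$\delta\sigma=\beta q_0$. As $\sigma(1)=1$, we have $\delta(1)=\beta s$.
We regard $\delta(1)$ as a section of $V_0\otimes\SO$.

\begin{prop} \label{universal}
There are a bounded complex $L$ of finitely generated free
$k[P\times\ee]$-modules in degrees $\leq0$, a morphism $\ell:L\to\CK$ in
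the derived category of $\tilde P\times\ee$, a chain map
$\gamma:K(\delta(1))\to L|_{b=0}$ on $P$, and an integer $e\geq0$ with
the following properties.
\begin{enumerate}
\item[(1)] The module $L^0$ has a basis whose images under $\ell$ are
pulled back from $H^0(\Gr\times\ee,\CK)$.
\item[(2)] On each chart the composition
$$
K(\delta(1))\xrightarrow{\ \gamma\ }L|_{b=0}\xrightarrow{\ \ell\ }
\CK|_{b=0}=\bigoplus_j\Omega^j_{\Gr}[j]\longrightarrow\Omega^c_{\Gr}[c]
$$
equals $\Delta^e$ times
$K(\beta s)\xrightarrow{\beta^*}K(s)
\xrightarrow{ds_1\wedge\cdots\wedge ds_c}\Omega^c_{\Gr}[c]$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\chi(\lambda)=\det(\lambda+b|_H)$, and let $B$ be the
$k[P\times\ee]$-subalgebra of $\Gamma(Z,\SO_Z)$ generated by the
coefficients of $\chi$. It is a finite module, because $Z$ is proper
over $P\times\ee$. Choose a finite free resolution $L\to B$ which sends
a basis of $L^0$ to monomials in these coefficients. Let $\ell$ be the
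induced morphism $L\to\SO_Z\simeq\CK$. Then (1) holds, since $\chi$ does
not involve $\delta$.

Now invert $\Delta$. Let $b'$ be the endomorphism of $E_0$ obtained from
$b\sigma$ by projecting along $E_1$. Differentiating the identity
$q(H)=0$ along the vector field of $b$, we see that $qb+\iota_bdq$
annihilates $H$. On the product of a chart with $\ee$ there is therefore
a unique $c\times c$-matrix $\bar b$ with
$\bar bq_0=(qb+\iota_bdq)\sigma$. Evaluation at $1$ gives
$$
\bar bs=q_0(b'(1))+\iota_bds.
$$
We obtain a chain map
$$
\psi:K(\delta(1))\xrightarrow{\beta^*}K(s)\xrightarrow{\adj(\bar b)}
K(\bar bs)\xrightarrow{(q_0,\,ds)^*}K(b'(1))\otimes\CK.
$$
Its composition with $\CK\to\SO_Z$ is
$\bar\psi=q_0^*\adj(\bar b)\beta^*$.

On $Z$ the vector field vanishes, so $\bar bq_0=q_0b'$, and $\sigma$
identifies the restriction of $b'$ to $\ker q_0$ with $b|_H$. Thus
$\det(\lambda+b')=\chi(\lambda)\det(\lambda+\bar b)$, and consequently
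$$
\adj(\lambda+b')\,(\delta\sigma)^*
=\chi(\lambda)\cdot q_0^*\adj(\lambda+\bar b)\,\beta^*.
$$
The entries on the left lie in $k[P\times\ee]_\Delta[\lambda]$. We
recover $\bar\psi$ from them by dividing by the monic polynomial
$\chi\in B[\lambda]$ and setting $\lambda=0$. Hence $\bar\psi$ does not
depend on the chart and is a chain map
$K(\delta(1))\to K(b'(1))\otimes B_\Delta$. Lift it, up to homotopy, to
$$
\tilde\gamma:K(\delta(1))\to K(b'(1))\otimes L_\Delta.
$$
Over each chart $(1\otimes\ell)\tilde\gamma=\psi$ in the derived
category, since $\CK\to\SO_Z$ is a quasi-isomorphism.

At $b=0$ the differential of $K(b'(1))$ vanishes, so we may project this
complex onto its term of degree zero. This turns $\tilde\gamma$ into a
chain map $K(\delta(1))\to L_\Delta|_{b=0}$. Its product with a suitable
power $\Delta^e$ extends to a chain map $\gamma$ on $P$. Property (2)
follows from the formula for $\psi$, as $\adj(\bar b)$ is the identity
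in degree $-c$.
\end{proof}

\section{The proof of Proposition~\ref{propA}}
\label{proofA}

We represent $C'$ by the \v Cech complex of a finite affine covering of
$X'$. Then $R\subseteq R'\subseteq C'$ are subcomplexes, and $Q'=C'/R'$
has no cohomology in degrees less than $\mu$. We represent the dual of
the triangle $R\to C\to Q$ by an exact sequence of bounded complexes of
$R$-modules
$$
0\to F_2\to F_1\to F_0\to0,\qquad
F_1\simeq\RG(Y,\omega_Y^\bullet),\quad F_0\simeq\omega_X^\bullet.
$$
We shall construct an integral kernel with values in $C'\otimes_kF_1$.

For $(y,a)\in X\times E_0$ let $b(y,a)\in\ee$ be left multiplication by
$\sigma_{y,y}(a)$, and put
$$
v(y,a)=\delta_{y,y}\sigma_{y,y}(a)\in V_0.
$$
Thus $v(y,a)$ is the infinitesimal action of $\sigma_{y,y}(a)$ on $y$,
and it is tangent to $X\cap\CO_y$. For a complex $F$ of $R$-modules put
$$
F^\natural=\Hom_{k[X\times E_0]}(K(v),\,F\otimes_kk[E_0]).
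$$
The number of parameters enters the construction only through the
following lemma.

\begin{lem} \label{depth}
$H^i(F_0^\natural)=0$ for $i<-\mu$.
\end{lem}

\begin{proof}
The zeros of $v$ over a point $y$ form a space isomorphic to
$\End_A(y)$. For $y\in X\cap\CU_j$ it has dimension $d^2-j$, while
$\dim(X\cap\CU_j)\leq j+\mu-\dim\CO_N$ by smoothness of
$G\times X\to\CU$. So the zero set of $v$ has dimension at most
$\mu+\dim E_0$. The cohomology of $K(v)$ lies in degrees $\leq0$ and is
supported on this set. Hence its dual with respect to
$\omega^\bullet_{X\times E_0}\simeq F_0\otimes_kk[E_0][\dim E_0]$ has no
cohomology in degrees less than $-\mu-\dim E_0$.
\end{proof}

Choose a dense principal open subset $U$ of $X$, contained in $\CO_M$,
over which $X'\to X$ and $Y\to X$ are isomorphisms. The spaces
$\Hom_A(x,M)$ form a vector bundle on $U$. After shrinking $U$ we can
therefore find a morphism $g:U\to G$ with $g(x)\in\Hom_A(x,M)$.

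Let $z$ be a coordinate on $\BP^1$, and regard $g(x)+z\cdot1$ as a
matrix up to a scalar. Let $W\subseteq U\times\BP^1$ be the open set
where it is invertible. This set contains $U\times\{0,\infty\}$. Define
$$
H:W\times U\to\Gr,\qquad H(x,z,y)=\Hom_A(M,y)\cdot(g(x)+z\cdot1).
$$
Then
$$
H(x,0,y)=\Hom_A(x,y)\qquad\text{and}\qquad H(x,\infty,y)=\Hom_A(M,y).
$$
Let $T\subseteq X'\times\BP^1\times Y\times\Gr$ be the closure of the
graph of $H$, and let $T_0$ and $T_\infty$ be the closures of the parts
of the graph with $z=0$ and $z=\infty$. Let $T_M\subseteq Y\times\Gr$ be
the closure of the graph of $y\mapsto\Hom_A(M,y)$. Both $T_0$ and
$T_\infty$ are modifications of $X'\times Y$, and
\begin{equation} \label{product}
T|_W\simeq W\times T_M,\qquad T_\infty=X'\times T_M.
\end{equation}
Put $D=T_0\cup T_\infty$, let $\mathcal I_D$ be its ideal in $T$, and
let $\omega_T(D)=\CH om(\mathcal I_D,\omega_T)$.

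We pull $\CK$ back to $T\times E_0$ by means of $H$ and $b(y,a)$. The
terms of $K(v)$ are the pull-backs of the sheaves $\Omega^j_S$ under
$y$. Hence a local section $\alpha$ of degree $-j$ of $\CK\otimes K(v)$
defines a K\"ahler $j$-form on $T$ depending on the parameter $a$. In
Steps~\ref{step1} and~\ref{step2} we suppress the factor $k[E_0]$ in
the targets of the maps.

\begin{step} \label{step1}
The formula
$\eta\otimes\alpha\mapsto\frac{dz}{z}\wedge\eta\wedge\alpha$, for
$\alpha$ of degree $-c$, defines a chain map
$$
\Phi:\omega_{X'}\otimes\CK\otimes K(v)\to\omega_T(D)[c].
$$
\end{step}

\begin{proof}
Let $\Gamma$ be a prime divisor of the normalization of $T$ whose
generic point lies over the domain of $\eta$. Suppose first that
$\Gamma$ dominates a component of $X'$. Then $\eta$ is regular at
$\Gamma$. By \eqref{product}, either $z$ is a unit at $\Gamma$, or
$\Gamma$ is a component of $D$ and $dz/z$ has a simple pole there.

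Otherwise the valuation of $\Gamma$ restricts to a multiple of a
divisorial valuation centred on $X'$. As $X'$ is pseudo-rational,
$\eta=f\,dw_1\wedge\cdots\wedge dw_c$, where $f$ and the $w_i$ belong to
the ring of this valuation and $w_1$ is a uniformizer. Let $w$ be a
uniformizer at $\Gamma$. Then, at $\Gamma$,
$$
dw_1\in w\,\Omega^1+\SO\,dw\qquad\text{and}\qquad
dz/z\in\Omega^1+\SO\,dw/w.
$$
Hence $\frac{dz}{z}\wedge\eta$ is regular at $\Gamma$. This proves that
$\Phi$ takes values in $\omega_T(D)$.

It remains to check that $\Phi$ annihilates boundaries, and we may do so
on $W\times U$. There $\Phi(\eta\otimes\alpha)$ depends only on the
image of $\alpha$ among the forms relative to $W$. The map
$y\mapsto\Hom_A(M,y)$ is $G$-equivariant on $\CO_M$. So the differential
of $H$ sends the vector field $v$ on the factor $U$ to the vector field
of $b(y,a)$. The differential of $\CK\otimes K(v)$ thus becomes
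contraction of relative forms with $v$. As $\dim U=c$, every relative
$(c+1)$-form is zero, and so is its contraction.
\end{proof}

For $j=0,\infty$, the residue of $\Phi$ along $T_j$ is, up to sign, the
chain map
$$
\Phi_j:\omega_{X'}\otimes\CK\otimes K(v)\to\omega_{T_j}[c],\qquad
\eta\otimes\alpha\mapsto(\eta\wedge\alpha)|_{T_j}.
$$
Let $p_j:T_j\to X'\times X$ be the projection, which is proper. Since
$X'$ is Cohen--Macaulay, the trace of $T_j\to X'\times Y$ gives a
morphism
$\mathbf Rp_{j*}\omega_{T_j}[c]\to\omega_{X'}\boxtimes F_1$.
Combining it with $\Phi_j$ we get
$$
(\omega_{X'}\boxtimes K(v))\otimes^{\mathbf L}\mathbf Rp_{j*}\CK
\to\omega_{X'}\boxtimes F_1.
$$
We have $\mathbf R\CH om(\omega_{X'},\omega_{X'})=\SO_{X'}$. Passing to
the adjoint morphism and taking global sections therefore gives
$$
\Tr_j:\RG(T_j\times E_0,\CK)\to C'\otimes_kF_1^\natural
$$
in the derived category of $k[X\times X\times E_0]$-modules.

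\begin{step} \label{step2}
For $\kappa\in H^0(\Gr\times\ee,\CK)$ there is
$\kappa'\in H^0(F_1^\natural)$ with $\Tr_0(\kappa)=1\otimes\kappa'$.
\end{step}

\begin{proof}
The sequence $0\to\mathcal I_D\to\SO_T\to\SO_D\to0$ has the dual
triangle
$$
\omega_D^\bullet\to\omega_T^\bullet\to
\mathbf R\CH om(\mathcal I_D,\omega_T^\bullet)\to\omega_D^\bullet[1].
$$
On the lowest cohomology sheaves the last arrow induces, up to sign, the
residue $\omega_T(D)\to\omega_{T_0}\oplus\omega_{T_\infty}$. Indeed,
this can be checked at the generic points of $D$, where $T$ is smooth by
\eqref{product}. Hence the residue followed by the trace of $D\to T$ is
zero in the derived category. The traces of $T_0$ and $T_\infty$ to
$X'\times Y$ factor through that of $T$, and $dz/z$ has opposite
residues at $0$ and $\infty$. Therefore $\Tr_0$ and $\Tr_\infty$ agree
on classes restricted from $T\times E_0$, in particular on $\kappa$.

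On $T_\infty=X'\times T_M$ the complex $\CK\otimes K(v)$ and the class
$\kappa$ are pulled back from $T_M\times E_0$. Both $\Phi_\infty$ and
the trace are external products of the identity of $\omega_{X'}$ with
the corresponding maps for $T_M$. Thus $\Tr_\infty(\kappa)$ has the
required form.
\end{proof}

Take $L$, $\ell$ and $\gamma$ from Proposition~\ref{universal}, and pull
$L$ back to $X\times X\times E_0$ under
$(x,y,a)\mapsto(\delta_{x,y},b(y,a))$. The equation $\delta_{x,y}H=0$
holds on a dense subset of $T_0$, hence on all of it. We thus have a
morphism $T_0\times E_0\to\tilde P\times\ee$, and $\ell$ induces
$$
L\longrightarrow\RG(T_0\times E_0,\CK)\xrightarrow{\ \Tr_0\ }
C'\otimes_kF_1^\natural.
$$
Since $L$ is a bounded complex of free modules, this composition is
represented by a chain map $\varphi$, unique up to homotopy.

\begin{step} \label{step3}
We can choose $\varphi$ so that
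$\varphi(L^0)\subseteq R\otimes_kF_1^\natural$ and the induced map
$L\to Q'\otimes_kF_0^\natural$ is zero.
\end{step}

\begin{proof}
By Proposition~\ref{universal}(1) and Step~\ref{step2}, the image of
each basis element of $L^0$ is cohomologous to a cocycle
$1\otimes\kappa'$. A homotopy defined on $L^0$ thus achieves the first
condition.

The induced map to $Q'\otimes_kF_0^\natural$ now factors through
$L/L^0$, a bounded complex of free modules in negative degrees. The
cohomology of $Q'$ lies in degrees $\geq\mu$. By Lemma~\ref{depth} and
the K\"unneth formula, $Q'\otimes_kF_0^\natural$ has no cohomology in
negative degrees. Hence the map from $L/L^0$ is null-homotopic. We lift
a null-homotopy along the surjection
$C'\otimes_kF_1^\natural\to Q'\otimes_kF_0^\natural$ and use it to
correct $\varphi$. This does not change $\varphi$ on $L^0$.
\end{proof}

We set $a=0$, so that $b=0$, and evaluate elements of $F_1^\natural$ at
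$1\in K(v)^0$. Composing with $\gamma$ we obtain an integral kernel
$$
\theta_1:K(x-y)\xrightarrow{\ \gamma\ }L|_{a=0}
\xrightarrow{\ \varphi\ }C'\otimes_kF_1^\natural|_{a=0}
\longrightarrow C'\otimes_kF_1.
$$
By Step~\ref{step3}, its image in $Q'\otimes_kF_0$ is zero. So it
induces integral kernels
$$
\theta_0:K\to R'\otimes_kF_0\qquad\text{and}\qquad
\theta_2:K\to Q'\otimes_kF_2.
$$
Let $u_i=u_{\theta_i}$. The first two squares in
Proposition~\ref{propA} commute by naturality. For the third one, write
$\theta_1=\theta'+\theta''$ with cochains
$\theta'\in\langle R',F_1\rangle$ and
$\theta''\in\langle C',F_2\rangle$. They lift $\theta_0$ and $\theta_2$,
respectively. Their differentials are opposite elements of
$\langle R',F_2\rangle$, and represent the images of $\theta_0$ and
$\theta_2$ under the two connecting maps to
$H^1\langle R',F_2\rangle=\Hom(Q,R'[1])$. Thus the third square commutes
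up to sign.

By Step~\ref{step3} we also have $\theta_1(K^0)\subseteq R\otimes_kF_1$.
Hence $\theta_2(K^0)=0$, and assertion (2) follows from
Lemma~\ref{kernel}(1).

Finally we restrict to $U\times U$. There $T_0$ is the graph of
$(x,y)\mapsto\Hom_A(x,y)$ and $F_1\simeq\Omega^c_U[c]$. Up to sign,
$\Tr_0$ followed by evaluation at $1$ pulls back $c$-forms from $\Gr$,
differentiating only in $y$. Near the diagonal $\Delta_{x,y}\neq0$, and
$\beta$ is injective at every point because $H=\ker\delta_{x,y}$. Since
$x-y=\beta s$, the functions $s_i$ generate the ideal of the diagonal.
By Proposition~\ref{universal}(2) and Lemma~\ref{kernel}(2), $u_0$ and
$u_1$ are multiplication by $\pm\Delta_{x,x}^e$ over $U$. This is a unit
of $\Sigma$, and dividing all the $u_i$ by it gives assertion (1).
\qed

\section{The proof of Proposition~\ref{propB}}
\label{proofB}

Let $X^\circ$ be the open set of points of $X$ whose orbits have
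codimension at most one in $\ov{\CO}_M$. Its complement has codimension
at least two, since $X$ meets finitely many orbits. Moreover $X^\circ$
is smooth, since the singular locus of the normal variety $G\star X$ is
invariant and has codimension at least two. By \cite[Lemma 2.3]{Zone},
a degeneration $y$ of $M$ of codimension one satisfies
$[M,y]=[y,M]=[M,M]$. Thus $\delta_{M,y}$ and $\delta_{y,M}$ have
constant rank $n=d^2-h$ on $X^\circ$.

Let $Y$ be the normalization of the closure in $X\times\Grass(V,n)$ of
the graph of
$$
X^\circ\to\Grass(V,n),\qquad x\mapsto\im\delta_{x,M}.
$$
The modification $Y\to X$ is an isomorphism over $X^\circ$. Let
$\CE_1\subseteq V\otimes\SO_Y$ be the tautological subbundle, and let
$\CF$ be its orthogonal complement for the trace form on $V=E^t$. Then
$\CF$ has rank $r=\dim V-n$, and $\det\CF\simeq\det\CE_1$. Over
$X^\circ$, the bundle $\CF$ is the kernel of the transpose of
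$\delta_{x,M}$, which is
$$
\partial_x:V\to E,\qquad\partial_x(\xi)=\sum_i(x_i\xi_i-\xi_iM_i).
$$
On the normal variety $Y\times X^\circ$ let $\CE$ be the saturation of
$\im\delta_{x,y}$ in $V\otimes\SO$. It has rank $n$. Determinants of
sheaves are understood as reflexive hulls.

\begin{lem} \label{det}
\begin{enumerate}
\item[(1)] Near the diagonal of $X^\circ\times X^\circ$ we have
$\CE=\delta_{x,y}(E_1)\oplus\CE_0$, where $\CE_0$ is a subbundle of
$V_0\otimes\SO$ of rank $c$.
\item[(2)]
$\det\CE\simeq\det\CF\boxtimes(\det\CF\otimes\omega_{X^\circ})^{-1}$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Near the diagonal $V=\delta_{x,y}(E_1)\oplus V_0$. So the
decomposition holds with $\CE_0$ the saturation of the image of
$\delta_{x,y}\sigma_{x,y}:E_0\to V_0$. This map has generic rank $c$,
and its rank at $(y,y)$ is $[N,N]-[y,y]\geq c-1$. Locally it is the
direct sum of an identity matrix of size $c-1$ and a matrix of generic
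rank one. The local rings are factorial, so the saturation of the image
of the latter is free. Hence $\CE_0$ is locally free.

Trivialize $\CE_0$ locally, let $\beta:\SO^c\to V_0\otimes\SO$ be its
inclusion, and write $x-y=\beta s$. At points of $\CO_M\times\CO_M$ the
matrix $\beta$ is injective. Thus $s$ vanishes on a dense subset of the
diagonal, and so on all of it. Consequently the coordinates of $s$, as
well as those of $\beta s$, generate the ideal $I$ of the diagonal.
Since $I/I^2$ is locally free of rank $c$, the matrix $\beta$ has rank
$c$ along the diagonal. This proves (1). It also shows that $\CE_0$
restricts to the normal bundle of the diagonal, so that $\det\CE$
restricts to $\omega_{X^\circ}^{-1}$.

(2) Let $g:U\to G$ be as in Section~\ref{proofA}. For $x\in U$ and
$y\in U$, respectively, we have
$$
\delta_{x,y}(fg(x))=\delta_{M,y}(f)g(x),\qquad
g(y)\delta_{x,y}(f)=\delta_{x,M}(g(y)f).
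$$
By the first equality, $\CE$ is isomorphic over $U\times X^\circ$ to the
pull-back of the bundle $\CE_2=\im\delta_{M,y}$ on $X^\circ$. Hence
$\det\CE\simeq\mathcal L\boxtimes\det\CE_2$ for some divisor class
$\mathcal L$ on $Y$. By the second equality, $\CE$ is isomorphic over
$Y\times U$ to the pull-back of $\CE_1$, so
$\mathcal L\simeq\det\CF$. Restriction to the diagonal now gives
$\det\CF\otimes\det\CE_2\simeq\omega_{X^\circ}^{-1}$.
\end{proof}

Let $\mathbf F\subseteq Y\times V$ be the total space of $\CF$, with
points $(x,\xi)$. On $\mathbf F\times X^\circ$ consider the sheaf
$$
\CE'=\Bigl\{(w,\zeta)\in\CE\oplus(V\otimes\SO);\;
\sum_iw_i\xi_i+\partial_y(\zeta)=0\Bigr\}.
$$
For $f\in E$ and $w=\delta_{x,y}(f)$ we have
$$
\sum_iw_i\xi_i+\partial_y(f\xi)=f\,\partial_x(\xi)=0.
$$
Taking $f=1$, we see that $(x-y,\xi)$ is a section of $\CE'$. The same
identity shows that the map $w\mapsto\sum w_i\xi_i$ from $\CE$ to the
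vector bundle $\operatorname{coker}\partial_y$ vanishes generically,
hence everywhere. We obtain an exact sequence
$$
0\to\ker\partial_y\to\CE'\to\CE\to0.
$$
By Lemma~\ref{det}(2),
$\det\CE'\simeq\det\CF\boxtimes\omega_{X^\circ}^{-1}$.

The rank of $\CE'$ is $\dim V_1+c+r$. Take the top exterior power of the
inclusion $\CE'\subseteq(V\oplus V)\otimes\SO$, and then its component
in $\det V_1\otimes\bigwedge^{c+r}(V_0\oplus V)$. As
$\Gamma(X^\circ,\omega_{X^\circ})=\omega_R$, this is an element
$$
\theta\in{\textstyle\bigwedge^{c+r}}(V_0\oplus V)\otimes_k
\Gamma(\mathbf F,\det\CF^*)\otimes_k\omega_R
\qquad\text{with}\qquad(x-y,\xi)\wedge\theta=0.
$$
Regard $\omega_R$ as a module on $S\times V$ supported on
$S\times\{0\}$. Then $\theta$ is an integral kernel for $S\times V$ with
values in $\Gamma(\mathbf F,\det\CF^*)[r]\otimes_k\omega_R[c]$. Writing
$J=(\omega_R[c])^\vee$, we get morphisms
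$$
J\xrightarrow{\ u_\theta\ }\Gamma(\mathbf F,\det\CF^*)[r]
\longrightarrow\RG(\mathbf F,\det\CF^*)[r]
$$
in the derived category of $k[S\times V]$-modules.

The complex $J$ is supported on $\xi=0$. So the composition factors
through cohomology with support in the zero section
$Y\subseteq\mathbf F$. The only nonzero local cohomology sheaf of
$\det\CF^*$ along $Y$ is
$$
\CH=\CH^r_Y(\det\CF^*)\simeq
\bigoplus_{j\geq0}(\operatorname{Sym}^j\CF^*)^*,
$$
where the decomposition is one of $\SO_Y$-modules. Its summand $\SO_Y$,
for $j=0$, is the part annihilated by the ideal of $Y$. Projecting onto
this summand we obtain
\begin{equation} \label{JtoC}
J\to\RG(Y,\CH)\to\RG(Y,\SO_Y)
\end{equation}
in the derived category of $\Sigma$-modules.

We claim that \eqref{JtoC} is an isomorphism over $X^\circ$, where
$J=\SO_X$ and $Y=X$. By Lemma~\ref{det}(1), near the locus
$\{x=y,\ \xi=0\}$ the element $\theta$ generates the determinant of the
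subbundle $\CE'\cap((V_0\oplus V)\otimes\SO)$, which has rank $c+r$. The
section $(x-y,\xi)$ of this subbundle vanishes in codimension $c+r$ on a
smooth variety, so it is regular. Hence $\theta$ generates the Koszul
cohomology in degree $c+r$. Equivalently, $u_\theta$ generates the sheaf
$$
\CE xt^r_{S\times V}(\SO_X,\det\CF^*\otimes\SO_{\mathbf F})
=\CH om_{S\times V}(\SO_X,\CH)=\SO_X
$$
over $X^\circ$. This proves the claim.

The dual of $\omega_R[c]\to\omega_X^\bullet$ is a morphism $R\to J$,
also an isomorphism over $X^\circ$. Its composition with \eqref{JtoC} is
given by an element of $\Gamma(Y,\SO_Y)=R$ which is invertible outside
codimension two, and hence invertible. So the natural map
$R\to\RG(Y,\SO_Y)$ factors through $J$. Since $J^\vee=\omega_R[c]$,
local duality gives $H^i_N(J)=0$ for $i\neq c$, and the proposition
follows.
\qed

\section{Corollaries and remarks}
\label{remarks}

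\noindent\textbf{\ref{remarks}.1.}
By \cite{Bgeo}, an orbit closure of a module over a path algebra is a
homogeneous fibre bundle whose fibre is the orbit closure of the
corresponding quiver representation. Hence Theorems~\ref{main1}
and~\ref{main2} hold for representations of any finite quiver. This
leads to the following version for Grassmannians.

\begin{cor}
Let $\Lambda$ be a finite dimensional algebra and let $W_1,\ldots,W_p$
be finite dimensional $\Lambda$-modules. Let $Z$ be the closure of an
orbit of the group of units $\Lambda^\times$ in
$\prod_i\Grass(W_i,n_i)$. Then every open subset of $Z$ which meets only
finitely many orbits is pseudo-rational.
\end{cor}

\begin{proof}
Define a representation $M_0$ of a quiver with vertices $0,\ldots,p$ as
follows. Place $\Lambda$ at $0$, with loops given by right
multiplication by the elements of a basis. Place $W_i$ at $i$, with an
arrow $\lambda\mapsto\lambda w$ from $0$ to $i$ for each $w$ in a basis
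of $W_i$. Then $\End(M_0)=\Lambda$.

Add vertices $i'$ with spaces $k^{n_i}$, and arrows $i'\to i$. Consider
the representations of the enlarged quiver which restrict to a point of
$\CO_{M_0}$ and whose new arrows are injective. They form a homogeneous
bundle over $\CO_{M_0}$. Its fibre is a $\Lambda^\times$-equivariant
principal $\prod_i\GL_{n_i}(k)$-bundle over the product of
Grassmannians. Under these bundles orbits correspond bijectively, and
$Z$ corresponds to an open subset of an orbit closure of a
representation. Now apply Theorem~\ref{main1} and Lemma~\ref{smooth}.
\end{proof}

This covers several classes previously treated by separate methods.
Triangular matrices give the Schubert varieties of type $\mathbb A$. The
algebra $\Lambda=k^m$ gives the torus orbit closures in Grassmannians,
whose normality is due to White \cite{Wh}. A linear subspace
$I\subseteq k^m$, viewed as an ideal of square zero in
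$\Lambda=k\oplus I$, gives the closure of $I$ in $(\BP^1)^m$ studied in
\cite{AB}.
\bigskip

\noindent\textbf{\ref{remarks}.2.}
For general group actions, finiteness of the number of orbits does not
imply normality. A cuspidal cubic has two orbits under the additive
group, and nilpotent orbit closures for orthogonal and symplectic groups
need not be normal \cite{KP}. What we use about modules is that the
isomorphisms from $x$ to $y$ form an open subset of the linear space
$\ker\delta_{x,y}$.
\bigskip

\noindent\textbf{\ref{remarks}.3.}
We do not know whether Theorem~\ref{main2}(2) holds without the
assumption on the singularities outside $\CO_N$. It does so in the two
extreme cases $\mu=0$ and $\mu=c-1$, by Theorem~\ref{main1} and
Theorem~\ref{main2}(1), respectively.

\begin{thebibliography}{99}

\bibitem{AB} F. Ardila and A. Boocher,
\textit{The closure of a linear space in a product of lines},
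J. Algebraic Combin. \textbf{43} (2016), 199--235.

\bibitem{BB} J. Bender and K. Bongartz,
\textit{Minimal singularities in orbit closures of matrix pencils},
Linear Algebra Appl. \textbf{365} (2003), 13--24.

\bibitem{BS} S. Bloch and V. Srinivas,
\textit{Remarks on correspondences and algebraic cycles},
Amer. J. Math. \textbf{105} (1983), 1235--1253.

\bibitem{BZ} G. Bobi\'nski and G. Zwara,
\textit{Schubert varieties and representations of Dynkin quivers},
Colloq. Math. \textbf{94} (2002), 285--309.

\bibitem{Bgeo} K. Bongartz,
\textit{A geometric version of the Morita equivalence},
J. Algebra \textbf{139} (1991), 159--171.

\bibitem{Bmin} K. Bongartz,
\textit{Minimal singularities for representations of Dynkin quivers},
Comment. Math. Helv. \textbf{69} (1994), 575--611.

\bibitem{CL} J. B. Carrell and D. I. Lieberman,
\textit{Holomorphic vector fields and Kaehler manifolds},
Invent. Math. \textbf{21} (1973), 303--309.

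\bibitem{CR} A. Chatzistamatiou and K. R\"ulling,
\textit{Higher direct images of the structure sheaf in positive
characteristic}, Algebra Number Theory \textbf{5} (2011), 693--775.

\bibitem{Har} R. Hartshorne, \textit{Residues and Duality},
Lecture Notes in Math. \textbf{20}, Springer, 1966.

\bibitem{KM} J. Koll\'ar and S. Mori,
\textit{Birational Geometry of Algebraic Varieties},
Cambridge University Press, 1998.

\bibitem{KP} H. Kraft and C. Procesi,
\textit{On the geometry of conjugacy classes in classical groups},
Comment. Math. Helv. \textbf{57} (1982), 539--602.

\bibitem{LT} J. Lipman and B. Teissier,
\textit{Pseudo-rational local rings and a theorem of Brian\c con--Skoda
about integral closures of ideals},
Michigan Math. J. \textbf{28} (1981), 97--116.

\bibitem{SZ} A. Skowro\'nski and G. Zwara,
\textit{Derived equivalences of selfinjective algebras preserve
singularities}, Manuscripta Math. \textbf{112} (2003), 221--230.

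\bibitem{Wh} N. White, \textit{The basis monomial ring of a matroid},
Adv. Math. \textbf{24} (1977), 292--297.

\bibitem{Zuni} G. Zwara,
\textit{Unibranch orbit closures in module varieties},
Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{35} (2002), 877--895.

\bibitem{Zbad} G. Zwara,
\textit{An orbit closure for a representation of the Kronecker quiver
with bad singularities}, Colloq. Math. \textbf{97} (2003), 81--86.

\bibitem{Zone} G. Zwara,
\textit{Regularity in codimension one of orbit closures in module
varieties}, J. Algebra \textbf{283} (2005), 821--848;
arXiv:math/0402359.

\bibitem{Ztwo} G. Zwara,
\textit{Orbit closures for representations of Dynkin quivers are regular
in codimension two}, J. Math. Soc. Japan \textbf{57} (2005), 859--880.

\bibitem{Zrat} G. Zwara,
\textit{Singularities of orbit closures in module varieties and cones
over rational normal curves}, arXiv:math/0507593.

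\bibitem{Zext} G. Zwara,
\textit{Codimension two singularities for representations of extended
Dynkin quivers}, arXiv:math/0603683.

\end{thebibliography}
\end{document}
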